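# Construction and Borel summability of the tensor field theory $T^4_5$, and of $T^4_4$ beyond the cardioid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rivasseau and Vignes-Tourneret proved that the free energy of the super-renormalizable tensor field theory $T^4_4$ is analytic and Borel summable in a small cardioid. We construct the just renormalizable, asymptotically free model $T^4_5$. At small renormalized coupling its measures converge to a non-Gaussian limit, and its free energy and all its Schwinger functions are Borel summable. For $T^4_4$ we continue the partition function to the whole domain $|\arg g|<3\pi/2$ and prove convergence of the measures for every $g>0$.

## 1. Introduction

### 1.1 The models

Let $d\in\{4,5\}$, $I=\{-N,\dots,N\}$ and $T\in(\mathbb C^I)^{\otimes d}$. For matrices $X_1,\dots,X_d$ on $\mathbb C^I$, write $\mathbf X=\sum_c1\otimes\cdots\otimes X_c\otimes\cdots\otimes1$. Define Hermitian matrices $M_c(T)$ by $\langle T,\mathbf XT\rangle=\sum_c\operatorname{Tr}X_cM_c$. For a monomial $P=\prod_{j=1}^qT_{n^j}\bar T_{m^j}$ put
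$$\mathcal Z_N[P]=\int P\,\exp\Big(-\sum_{n\in I^d}(\zeta n^2+\mu)|T_n|^2-\frac\lambda2\sum_{c=1}^d\operatorname{Tr}M_c^2\Big)\prod_n\frac{d^2T_n}{\pi},$$
where $n^2=\sum_cn_c^2$.

The partition function is $\mathcal Z_N=\mathcal Z_N[1]$, and the Schwinger functions are $S_N[P]=\mathcal Z_N[P]/\mathcal Z_N$. For real parameters with $\lambda>0$, they are the moments of a probability measure $\nu_N$. Rescaling $T$ by $\lambda^{-1/4}$ continues $\mathcal Z_N[P]$ to all complex $\zeta,\mu$ and to the Riemann surface of $\log\lambda$. Sectors $\mathcal S(\delta,\theta)=\{0<|g|<\delta,\ |\arg g|<\theta\}$ are taken on the Riemann surface of the logarithm.

### 1.2 Previous results

Rivasseau and Vignes-Tourneret [1] constructed the free energy of $T^4_4$ and proved its Borel summability in a cardioid $|g|<\delta\cos^2(\frac12\arg g)$, with $\delta$ small. Rank three is treated in [2, 3]. Chandra and Ferdinand [4] proved tightness of the real-field versions of $T^4_3$ and $T^4_4$ without a smallness assumption. Analyticity at large coupling was obtained in [10] for models that need no ultraviolet renormalization.

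The construction of $T^4_5$ is posed as the next problem in [1]. This model is perturbatively renormalizable [6], and its melonic equations were studied in [7]. The strongest result we know is [5], which controls a modified renormalization group flow and gives evidence for non-perturbative asymptotic freedom. We know of no earlier construction.

### 1.3 Renormalization conditions

Sequences indexed by $m\in I$ depend only on $|m|$, unless they are integration variables. We always take $\lambda=g\zeta$ and set $a_k=\zeta k^2+\mu/d$. Given numbers $Z_0,\dots,Z_N$, put
$$E_k=\tfrac1d+k^2Z_k,\qquad G(n)=\Big(\sum_cE_{n_c}\Big)^{-1},\qquad\rho_k=\sum_pG_k(p),\qquad B_{kl}=\sum_pG_k(p)G_l(p),$$
where $p\in I^{d-1}$ and $G_k(p)=G(k,p)$.

**Rank five.** We impose
$$\frac1{Z_k}=1-g(B_{00}-B_{0k}),\qquad\frac1\zeta=1-gB_{00},\qquad\mu=1-5\lambda\rho_0.\tag{1}$$
Since $\rho_0-\rho_k=k^2Z_kB_{0k}$, this gives
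$$\frac1{gZ_k}=\frac1\lambda+B_{0k},\qquad E_k=a_k+\lambda\rho_k.\tag{2}$$
Thus $G$ is the melonic two-point function, with unit mass and $Z_0=1$. The coupling $g=\lambda/(1+\lambda B_{00})$ is the melonic four-point vertex at zero momentum. This is the usual zero-momentum subtraction of the divergent two- and four-point graphs.

**Rank four.** Let $G^0(n)=(1+n^2)^{-1}$, and define successively
$$\rho^0_k=\sum_pG^0(k,p),\qquad e^1_k=\rho^0_k-\rho^0_0,$$
$$\rho^1_k=-\sum_pG^0(k,p)^2\Big(e^1_k+\sum_ie^1_{p_i}\Big),\qquad e^2_k=\rho^1_k-\rho^1_0.$$
We take $\zeta=1$ and $\mu=1-4g\rho_0^0-4g^2\rho^1_0$. This subtracts the two divergent mass graphs of [1].

### 1.4 Results

We say that holomorphic functions $f_N$ on a sector *converge in the Borel sense* if they converge locally uniformly and
$$\Big|f_N(g)-\sum_{j<r}f_{N,j}g^j\Big|\le C^{r+1}r!\,|g|^r\qquad(r\ge0)\tag{3}$$
with $C$ independent of $N$. By induction on $j$, the coefficients $f_{N,j}$ then converge, and the limit function satisfies (3). If the half-opening exceeds $\pi/2$, the Nevanlinna–Sokal theorem [11] shows that the limit is the Borel sum of the renormalized series $\sum_j(\lim_Nf_{N,j})g^j$.

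**Theorem 1 (rank five).** *There is $\delta>0$ such that, for all $N$, (1) has a holomorphic solution on $\mathcal S(\delta,3\pi/5)$, real for $g>0$, with $|\zeta|\asymp1+|g|\log N$. Moreover:*

*(a) The free energy $\log(\mathcal Z_N/\mathcal N_N)$ and every $S_N[P]$ converge in the Borel sense on this sector. Here $\mathcal N_N$ is the explicit tree and one-loop factor (9).*

*(b) For $0<g<\delta$, the measures $\nu_N$ converge weakly in $H^{-s}(\mathbb T^5)$, $s>3/2$. The limit has moments $\lim_NS_N[P]$ and is determined by them.*

*(c) The limit is not Gaussian: $\mathbb E|T_0|^4-2(\mathbb E|T_0|^2)^2=-10g+O(g^2)$.*

The bare coupling $\lambda/\zeta^2\asymp g/(1+g\log N)$ tends to zero. This is asymptotic freedom.

**Theorem 2 (rank four).** *Let $\widehat{\mathcal Z}_N=\mathcal Z_Ne^{-\mathcal T_N}$, where $\mathcal T_N$ is the Taylor polynomial of degree four of $\log\mathcal Z_N$ at $g=0^+$.*

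*(a) $\widehat{\mathcal Z}_N$ and every $\widehat{\mathcal Z}_NS_N[P]$ converge locally uniformly on $\mathcal S(\infty,3\pi/2)$. The limit of $\widehat{\mathcal Z}_N$ is positive on $(0,\infty)$.*

*(b) For each $\theta<3\pi/2$ there is $\delta>0$ such that $\log\widehat{\mathcal Z}_N$ and every $S_N[P]$ converge in the Borel sense on $\mathcal S(\delta,\theta)$.*

*(c) For every $g>0$, the conclusion of Theorem 1(b) holds in $H^{-s}(\mathbb T^4)$, $s>1$.*

The vacuum graphs subtracted in [1] have order at most four, so our free energy differs from theirs by a polynomial in $g$. Theorem 2(b) therefore strictly extends their main theorem.

The proof reduces the intermediate-field integral to $d(2N+1)$ scalar variables. It uses a block version of the triangular-integral formula of Eynard and Prats Ferrer [8], which extends the Harish-Chandra–Itzykson–Zuber formula. The Laplacian acts as an external field, as in Kontsevich's model. We then expand about the melonic saddle, as was done for invariant tensor models in [9].

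**Conventions.** For multi-indices, $|n|$ is the sup norm and $\langle n\rangle=1+|n|$. For matrices, $\|\cdot\|_p$ is the Schatten norm. Constants $C,c>0$ do not depend on $N$ or $g$. They may depend on $P$, but smallness thresholds do not. The cutoff is always large enough to contain the indices of $P$.

## 2. Reduction to eigenvalues

Let $\Pi_k$ project $\mathbb C^I$ onto the *block* of coordinates $\pm k$, for $0\le k\le N$. Let $\mathfrak l$, $\mathfrak n_+$ and $\mathfrak n_-$ be the block diagonal, strictly block upper and strictly block lower matrices. If $x\in\mathfrak l$ has eigenvalues $x_{\pm k}$ in block $k$, put
$$J(x)=\det(\operatorname{ad}_x|_{\mathfrak n_-})=\prod_{|m|<|n|}(x_n-x_m).$$

Let $A\in\mathfrak l$ with $J(A)\ne0$. For $\tilde h,V\in\mathfrak n_-$ and $h=1+\tilde h$, the equation $h^{-1}Ah=A+V$ reads $[A,\tilde h]=V+\tilde hV$. By induction on the distance from the diagonal, $\tilde h\mapsto V$ is a polynomial bijection with polynomial inverse and Jacobian $J(A)$.

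**Lemma 3.** *Let $\lambda>0$. Let $\sigma$ be Hermitian with density proportional to $e^{-\operatorname{Tr}\sigma^2/2\lambda}$, and let $y$ be its block diagonal part. Let $U\in\mathfrak n_+$ be independent of $y$, with independent standard complex Gaussian entries, and let $h$ correspond to $V=\lambda U^*$. For every polynomial $F$,*
$$\mathbb EF(A+i\sigma)=\mathbb E\Big[\frac{J(x)}{J(A)}F\big(h(x+U)h^{-1}\big)\Big],\qquad x=A+iy.$$

*Proof.* Consider $\Psi(x,U,V)=h(x+U)h^{-1}$. Its differential is
$$\operatorname{Ad}_h\big(dx+dU+[h^{-1}dh,x+U]\big).$$
The maps $\operatorname{Ad}_h$ and $d\tilde h\mapsto h^{-1}dh$ have determinant one. Modulo $\mathfrak l\oplus\mathfrak n_+$, the map $\operatorname{ad}_{x+U}$ is triangular on $\mathfrak n_-$ with diagonal part $\operatorname{ad}_x$. So $\Psi$ has Jacobian $\pm j$, where $j=J(x)/J(A)$, and is biholomorphic near $(A,0,0)$. It pulls $Q=\frac12\operatorname{Tr}(X-A)^2$ back to $Q'=\frac12\operatorname{Tr}(x-A)^2-\operatorname{Tr}UV$.

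Wick's rule for the weight $e^{Q'/\lambda}$ defines a functional $\langle\cdot\rangle'$ from holomorphic germs to $\mathbb C[[\lambda]]$. It annihilates $\lambda\operatorname{div}\xi'+\xi'\cdot\nabla Q'$ for every vector field $\xi'$. For $\xi'=j\,(D\Psi)^{-1}\xi\circ\Psi$, this expression equals $j\,(\lambda\operatorname{div}\xi+\xi\cdot\nabla Q)\circ\Psi$.

Hence $F\mapsto\langle j\,F\circ\Psi\rangle'$ satisfies the Gaussian integration by parts identities of $A+i\sigma$. These determine it on polynomials up to the factor $\langle j\rangle'$. For polynomial $F$ the formal expectations are actual expectations, so it remains to show $\langle j\rangle'=1$.

On class functions, the Laplacian of $\mathfrak l$ is $\Delta_0^{-1}(\sum_m\partial_m^2)\Delta_0$, where $\Delta_0=\prod_{k\ge1}(x_k-x_{-k})$. The product $\Delta_0J$ is, up to sign, the Vandermonde determinant, which is harmonic. So $J$ is harmonic and $\mathbb EJ(A+iy)=J(A)$. ∎

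From now on $A=\operatorname{diag}(a_m)$. The equation for $h$ becomes $h^{-1}A_0h=A_0+gU^*$, with $A_0=\operatorname{diag}(m^2)$. It involves only the renormalized coupling.

Given numbers $x=(x_{c,m})$, let $X_c=h_c(u_c\operatorname{diag}(x_c)u_c^*+U_c)h_c^{-1}$. Here $u_c$ is a Haar distributed block diagonal unitary, and the colours are independent. Define
$$O_N(x)=\mathbb E\sum_{\pi\in\mathfrak S_q}\prod_{j=1}^q(\mathbf X^{-1})_{n^jm^{\pi(j)}}.$$

**Lemma 4.** *Suppose $g$ is bounded and $\operatorname{Re}(e^{-i\alpha}x_{c,m})\ge c\langle m\rangle^2$ for some real $\alpha$, and likewise for $x'$. Then, for $L\le N$,*
$$|O_N(x)|\le C,\qquad|O_N(x)-O_L(x)|\le CL^{-1/2},\qquad|O_N(x)-O_N(x')|\le C\sup_{c,m}\frac{|x_{c,m}-x'_{c,m}|}{\langle m\rangle^2}.$$

*Proof.* Fix a colour and put $Y=\sum_k\langle k\rangle^{-2}\|U\Pi_k\|_2$. The matrix $U\Pi_k$ has $O(k)$ entries. So $Y$ has all exponential moments, uniformly in $N$, and its tail $k>L$ is $O(L^{-1/2})$ in every $L^p$.

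Expand $\exp(-te^{-i\alpha}(u\operatorname{diag}(x)u^*+U))$ in its Dyson series in $U$, and insert a projection $\Pi_{k_i}$ after the $i$-th factor $U$. Only increasing chains $k_1<k_2<\cdots$ contribute. The norm is therefore at most
$$e^{-ct/2}\prod_k\big(1+C\langle k\rangle^{-2}\|U\Pi_k\|_2\big)\le e^{-ct/2+CY}.\tag{4}$$

The column $f=h^{-1}e_n$ satisfies $\Pi_kf=g(n^2-k^2)^{-1}(U\Pi_k)^*f$ for $k>|n|$. It too is a sum over increasing chains, so $\|f\|\le e^{CY}$ for fixed $n$. A fixed row of $h$ is a polynomial in $g$ and finitely many entries of $U^*$.

Now use $\mathbf X^{-1}=e^{-i\alpha}\int_0^\infty\bigotimes_c\exp(-te^{-i\alpha}X_c)\,dt$ and Hölder's inequality to get the first bound. Passing from $N$ to $L$ deletes exactly the chains that contain some $k>L$, which gives the second. The third follows from the first by Cauchy's estimate. ∎

Define
$$\omega(dx)=\frac{J(x)}{J(a)}\prod_{k\ge1}\frac{-(x_k-x_{-k})^2}{2\lambda}\prod_{m\in I}\frac{e^{(x_m-a_m)^2/2\lambda}\,dx_m}{i\sqrt{2\pi\lambda}}.$$

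**Proposition 5.** *If $\zeta\ne0$ and $|\arg\lambda-2\alpha|<\pi/2$, then*
$$\mathcal Z_N[P]=\int O_N(x)\prod_{n\in I^d}\Big(\sum_cx_{c,n_c}\Big)^{-1}\prod_c\omega(dx_c).\tag{5}$$
*Each $x_{c,m}$ runs along any contour in $\operatorname{Re}(e^{-i\alpha}x)>0$ that has direction $ie^{i\alpha}$ outside a compact set.*

*Proof.* First let $\zeta,\mu,\lambda>0$. Use $e^{-\lambda\operatorname{Tr}M_c^2/2}=\mathbb Ee^{-i\operatorname{Tr}\sigma_cM_c}$ and integrate over $T$. This gives
$$\mathcal Z_N[P]=\mathbb E\Big[\det(\mathbf X^{-1})\sum_\pi\prod_j(\mathbf X^{-1})_{n^jm^{\pi(j)}}\Big],\qquad X_c=A+i\sigma_c.$$

Replace every $\mathbf X^{-1}$ by a Taylor polynomial of $\int_0^\tau e^{-t\mathbf X}dt$, and apply Lemma 3 to each colour. Let the degree tend to infinity, using Gaussian domination. Then let $\tau\to\infty$, using $\operatorname{Re}\mathbf X\ge\mu$ on one side and (4) on the other. By triangularity, the determinant depends only on the eigenvalues. Diagonalizing the $2\times2$ blocks gives (5) with $\alpha=0$.

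Shift the contours to $\operatorname{Re}x=1$. Both sides are then holomorphic for $\zeta\neq0$, all $\mu$, and $\operatorname{Re}\lambda>0$. Both are homogeneous of the same degree under $(\zeta,\mu,\lambda,x)\mapsto(t\zeta,t\mu,t^2\lambda,tx)$, because Wick's rule is invariant under $(U,U^*)\mapsto(tU,U^*/t)$. Take $t=e^{i\alpha}$, and deform the contours by Cauchy's theorem. ∎

## 3. The saddle point

Fix a sector $\mathcal S=\mathcal S(\delta_0,\theta_0)$, write $\theta=\arg g$, and make the following choices.

| | $\theta_0$ | $\delta_0$ | $\alpha$ | $w_k$ | $v_k$ |
|---|---|---|---|---|---|
| $d=5$ | $3\pi/5$ | small | $3\theta/4$ | $1+\lvert g\rvert\log\langle k\rangle$ | $(1/\lambda+B_{kk})^{-1}$ |
| $d=4$ | any value $<3\pi/2$ | any finite value | $\theta/3$ | $1$ | $g$ |

In rank four, constants may depend on $\delta_0$ and $\theta_0$. Put $w_n=w_{|n|}$ and $r_k=(E_k-a_k)/\lambda-\rho_k$. By (2), $r=0$ in rank five.

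**Lemma 6.** *There are $Z_k(g)$, holomorphic on $\mathcal S$, real for $g>0$, and solving (1) if $d=5$, with the following properties.*

*(D1) $\operatorname{Re}(e^{-i\alpha}E_k)\asymp|E_k|\asymp w_k\langle k\rangle^2$, $\ |v_k|\asymp|g|w_k$ and $\|r\|_{\ell^2}\le C$. For $l>k$, $|E_l-E_k|\asymp w_l(l^2-k^2)$. In particular $|G(n)|\asymp w_n^{-1}\langle n\rangle^{-2}$.*

*(D2) $|\arg\lambda-2\alpha|$ and $|\arg v_k-2\alpha|$ are at most $\pi/2-c$.*

*(D3) Replacing $N$ by any $N'>N$ multiplies $E_k$ and $v_k$ by $1+O(\langle k\rangle/N)$, and $E_l-E_k$ by $1+O(l/N)$. It changes $r$ by $O(N^{-1/4})$ in $\ell^2$.*

*For some $c_1>0$, the $Z_k$ extend holomorphically to the disc $|g|<\min(\delta_0,c_1/\log\langle N\rangle)$, where (D1) holds with $\alpha=0$.*

*Proof for $d=5$.* By symmetry assume $\theta\ge0$. Write $Z_k=1+g\sum_{j=1}^ku_j/j$. Taking differences in $k$, the first equation of (1) becomes $u=\mathcal F(u)$, where
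$$\mathcal F_k(u)=kZ_{k-1}Z_k(E_k-E_{k-1})\sum_pG_0(p)G_{k-1}(p)G_k(p).$$
At $g=0$ this is a number $b_k$ in a fixed interval $[b_-,b_+]\subset(0,\infty)$, for all $1\le k\le N$. We work in the closed set
$$\mathcal U=\{u:\ |\arg u_k|\le0.01,\ \ b_-/2\le\operatorname{Re}u_k\le2b_+\}.$$

For $u\in\mathcal U$, all $Z_k$ and $E_k$ lie in the convex cone $-0.01\le\arg z\le\theta+0.01$. Its directions are within $\pi/2-c$ of $\alpha$. Hence $|Z_k|\asymp w_k$, and the bounds on $E_k$ and $G$ in (D1) hold. On the disc they hold because $|Z_k-1|\le0.005$ for small $c_1$.

Fix $k$, and put $\varrho_j=Z_j/Z_k$ and $\mathcal L_j=|\log(\langle j\rangle/\langle k\rangle)|$. Then $|\varrho_j-1|\le C|g|\mathcal L_j$. If $|u_j-u_j'|\le\epsilon j^s$ for all $j$, where $s\in\{0,1\}$, then
$$|\varrho_j-\varrho_j'|\le C|g|\epsilon(j+k)^s\mathcal L_j.$$
This uses $|Z_k-Z_k'|\le C\epsilon k^sw_k$. The map $\mathcal F_k$ depends only on these ratios:
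$$\mathcal F_k=k\varrho_{k-1}\big(k^2-(k-1)^2\varrho_{k-1}\big)\sum_p\prod_{i=0,\,k-1,\,k}Z_kG_i(p),\qquad\frac1{Z_kG(n)}=\varrho_0+\sum_cn_c^2\varrho_{n_c}.$$

We have $|Z_kG(n)|\le C(1+\mathcal L_{|n|})\langle n\rangle^{-2}$, and $\langle j\rangle^2(1+\mathcal L_j)$ is increasing in $j$. Moreover,
$$k^2\sum_{p\in\mathbb Z^4}(1+\mathcal L_{|p|})^5\langle p\rangle^{-2}(k+\langle p\rangle)^{s-4}\le Ck^s.$$
Varying one factor of $\mathcal F_k$ at a time therefore gives
$$|\mathcal F_k(u)-b_k|\le C|g|,\qquad|\mathcal F_k(u)-\mathcal F_k(u')|\le C|g|\epsilon k^s.$$
For small $\delta_0$, $\mathcal F$ maps $\mathcal U$ into itself and is a contraction in both weighted norms. Its fixed point is holomorphic in $g$ and real for $g>0$.

Raising the cutoff adds $O(k^2/N^2)$ to $\mathcal F_k$. By the case $s=1$, it changes $u_k$ by $O(k/N)$, and hence $Z_k$ by $O(|g|k/N)$. The claims on $E_l-E_k$ follow from
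$$E_l-E_k=(l^2-k^2)Z_l+gk^2\sum_{k<j\le l}u_j/j.$$

Next, (D1) for $G$ gives
$$\sum_{|p|\le j}|G_0(p)|\le\frac{C\langle j\rangle^2}{w_j},\qquad\sum_{|p|>j}|G_0(p)|^3\le\frac C{w_j^3\langle j\rangle^2}.\tag{6}$$
By (2),
$$\frac1\lambda=\frac1{gZ_N}-B_{0N},\qquad\frac1{v_k}=\frac1{gZ_k}-k^2Z_k\sum_pG_0(p)G_k(p)^2.$$
By (6), the subtracted terms are $O(w_N^{-2})$ and $O(w_k^{-2})$. The second changes by $O(w_k^{-2}k/N)$ when the cutoff is raised. This proves (D3) for $v_k$, and
$$\zeta=Z_N(1+O(g)),\qquad v_k=gZ_k(1+O(g)).$$
The arguments of $\lambda$ and $v_k$ thus lie in $[\theta-0.02,\,2\theta+0.02]$, which gives (D2).

*Proof for $d=4$.* The definitions give
$$e^1_l-e^1_k=-(l^2-k^2)\sum_pG^0(k,p)G^0(l,p),$$
$$e^2_k=-e^1_k\sum_pG^0(k,p)^2+\sum_p\big(G^0(0,p)^2-G^0(k,p)^2\big)\sum_ie^1_{p_i}.$$
Hence $e^1_l-e^1_k=O((l^2-k^2)/l)$ for $l>k$, and $e^2_k=O(\log\langle k\rangle)$. Raising the cutoff changes these by $O((l^2-k^2)/N)$ and $O(k/N)$ respectively.

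Set $Z_k=1+(ge^1_j+g^2e_j^2)/j^2$ with $j=\max(k,k_0)$, and take $N\ge k_0$. For a large fixed $k_0$, both $Z_k$ and $(E_l-E_k)/(l^2-k^2)$ are as close to $1$ as we wish on $|g|\le\delta_0$. This proves everything except the claims on $r$.

Write $1/G=1/G^0+e$ and $e'=e-g\sum_ce^1_{n_c}$. For $k\ge k_0$,
$$r_k=\sum_p\big[(G^0)^2(e'-G\cdot e\cdot e)\big](k,p).$$
For $k<k_0$ there is an extra bounded term, which changes by $O(1/N)$. With $n=(k,p)$, the summand is $O(\langle n\rangle^{-4}\log(1+\langle n\rangle))$ and changes by $O(\langle n\rangle^{-3}/N)$. So $|r_k|\le C\langle k\rangle^{-2/3}$, and its change is at most $CN^{-1/4}\langle k\rangle^{-2/3}$. ∎

## 4. The eigenvalue integral

### 4.1 Contours and normalization

Fix a small $\eta>0$. In rank five, $\delta_0$ is chosen after $\eta$. For $|g|\le\delta\le\delta_0$ put $R_m=\eta\delta^{-1/2}\langle m\rangle^{1/6}$. Constants below do not depend on $\delta$.

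In (5) take $x_{c,m}=E_m+\xi_{c,m}$ and $\xi_{c,m}=i\sqrt{v_m}\,\psi_m(y_{c,m})$, with $y_{c,m}\in\mathbb R$ and
$$\psi_m(y)=\begin{cases}y,&|y|\le R_m,\\ \operatorname{sgn}(y)\big(R_m+e^{i(\alpha-\frac12\arg v_m)}(|y|-R_m)\big),&|y|>R_m.\end{cases}$$
By (D2), $|\psi_m(y)|\asymp|y|$. On the middle segment,
$$|\xi_{c,m}|\le C\eta\,w_m^{1/2}\langle m\rangle^{1/6}.\tag{7}$$
On the outer rays $\operatorname{Re}(e^{-i\alpha}\xi_{c,m})$ is constant. So, for small $\eta$, we have $\operatorname{Re}\,e^{-i\alpha}(E_m+s\xi_{c,m})\ge cw_m\langle m\rangle^2$ for all $s\in[0,1]$. The contours are admissible, and Lemma 4 applies on them.

Put
$$z_{n,c}=G(n)\xi_{c,n_c},\qquad z_n=\sum_cz_{n,c},\qquad\ell(z)=z-\log(1+z),\qquad\ell_3(z)=\ell(z)-z^2/2.$$
For each $n$, the points $1+\sum_cs_cz_{n,c}$ with $s_c\in[0,1]$ lie in a half-plane at distance at least $c$ from $0$. There,
$$|\ell'(z)|\le C\min(1,|z|),\qquad|\ell''(z)|+|\ell'''(z)|\le C.\tag{8}$$

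Define a symmetric matrix $K$ by requiring, for $\xi=i\sqrt v\,y$, that
$$\frac1{2\lambda}\sum\xi_{c,m}^2+\frac12\sum_nz_n^2=-\frac12|y|^2-\frac12\,y\cdot Ky.$$
For $c\ne c'$ its entries are $K_{cm,c'm'}=\sqrt{v_m}\sqrt{v_{m'}}\sum_{p\in I^{d-2}}G(m,m',p)^2$.

In rank five there are no other entries, and
$$|K_{cm,c'm'}|\le\frac{C|g|}{\max(w_m,w_{m'})(\langle m\rangle+\langle m'\rangle)},\qquad\|K\|_2^2\le C|g|^2\sum_k\frac1{\langle k\rangle w_k^2}\le C|g|.$$
The last sum converges because of asymptotic freedom.

In rank four the entries above are $O(|g|(\langle m\rangle+\langle m'\rangle)^{-2})$. There are also diagonal entries $gB_{mm}=O(|g|/\langle m\rangle)$. In both ranks, $K$ converges in Hilbert–Schmidt norm as $N\to\infty$, by dominated convergence.

Let $\gamma$ be the law of the eigenvalues $y_{c,\pm k}$ of independent standard GUE matrices, one for each block $(c,k)$. Then $y\cdot Ky$ is a quadratic form in the Gaussian matrix entries, with Hilbert–Schmidt norm at most $2\|K\|_2$. Likewise, $b\cdot y$ is linear in these entries whenever $b_{c,m}=b_{c,-m}$.

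Set $\kappa_N=\det(1+K)^{-1/2}$ if $d=5$, and $\kappa_N=\exp(-\frac12\mathbb E_\gamma\,y\cdot Ky)$ if $d=4$. Define
$$\mathcal N_N=\kappa_N\prod_nG(n)\,\Big[e^{\sum_m(E_m-a_m)^2/2\lambda}\,\frac{J(E)}{J(a)}\Big(\frac{v_0}\lambda\Big)^{1/2}\prod_{k\ge1}\Big(\frac{v_k}\lambda\Big)^2\Big]^d.\tag{9}$$
Square roots are continued from $g>0$.

Since $\sum_{c,m}\rho_m\xi_{c,m}=\sum_nz_n$, formula (5) becomes
$$F_N[P]:=\frac{\mathcal Z_N[P]}{\mathcal N_N}=\frac1{\kappa_N}\int e^{\Xi}\,O_N(x)\prod_c\frac{J(x_c)}{J(E)}\prod_{c,\,k\ge1}\frac{(\psi_{c,k}-\psi_{c,-k})^2}2\prod_{c,m}\frac{d\psi_{c,m}}{\sqrt{2\pi}},\tag{10}$$
where $\psi_{c,m}=\psi_m(y_{c,m})$ and
$$\Xi=\sum_{c,m}\Big(\frac{\xi_{c,m}^2}{2\lambda}+r_m\xi_{c,m}\Big)+\sum_n\ell(z_n).$$
Let $F_N^\delta$ be the part of (10) where $|y_{c,m}|\le R_m$ for all $c,m$.

**Proposition 7.** *For $g\in\mathcal S$ with $|g|\le\delta\le\delta_0$:*

*(a) $|F_N^\delta|\le C$ and $|F_N-F_N^\delta|\le Ce^{-c/\delta}$.*

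*(b) $F_N$ converges as $N\to\infty$.*

*(c) $|F^\delta_N-F^\delta_{N'}|\le CN^{-1/8}$ for $N'>N$.*

*(d) If $\delta\log\langle N\rangle\le c_1$, then $F_N^\delta$ extends holomorphically to $|g|<\delta$ and is bounded there by $C$.*

The proof occupies the rest of this section.

### 4.2 Separating small and large blocks

Call a block $(c,k)$ *large* if $\max_\pm|y_{c,\pm k}|>R_k$. Split (10) according to the set $\Lambda$ of large blocks. Write $y=y'+y''$, $\xi=\xi'+\xi''$ and $z=z'+z''$, where double primes denote the parts supported in $\Lambda$. Put $D=\sum|\xi''_{c,m}|/w_m$.

By (7), $|z_n'|\le C\langle n\rangle^{-11/6}$. Hence $\sum_n|\ell_3(z_n')|\le C\sum_n\langle n\rangle^{-11/2}\le C$. By (8),
$$\ell(z'+z'')=\ell(z')+\ell(z'')+z'\ell'(z'')+O(|z'|^2|z''|).$$
The errors sum to $O(D)$, since $\sum_{p\in\mathbb Z^{d-1}}\langle p\rangle^{-17/3}<\infty$. Therefore
$$\Xi=-\tfrac12|y'|^2-\tfrac12y'\cdot Ky'+r\cdot\xi'+\sum_n\ell_3(z'_n)+\beta\cdot y'+\Xi''+O(D),\tag{11}$$
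where $\beta$ is supported on the small blocks and
$$\Xi''=\frac1{2\lambda}\sum(\xi''_{c,m})^2+\sum_n\ell(z_n''),\qquad\beta_{c,l}=i\sqrt{v_l}\sum_{n:\,n_c=l}G(n)\ell'(z_n'').$$

Next, $J(x_c)/J(E)=\prod_{|m|<|n|}(1+o'_{mn}+o''_{mn})$, where $o_{mn}=(\xi_{c,n}-\xi_{c,m})/(E_n-E_m)$. By (D1) and (7),
$$|o'_{mn}|\le\frac{C\eta\langle n\rangle^{-5/6}}{|n|-|m|}\le\frac12,\qquad\sum|o_{mn}'|^2\le C,\qquad\sum|o''_{mn}|\le CD.$$
So the product equals $\prod(1+o'_{mn})$ times a factor of modulus at most $e^{CD}$. Summing also over colours, define
$$b\cdot y'=r\cdot\xi'+\sum o'_{mn},\qquad W=\sum_n\ell_3(z_n')+\sum\big(\log(1+o'_{mn})-o'_{mn}\big).$$
Then $|W|\le C$. Also $\|b\|\le C$, because $\sum_{|n|\ne|m|}|n^2-m^2|^{-1}\le C\log(1+\langle m\rangle)/\langle m\rangle$. Both $b$ and $\beta$ are even in $m$.

Let $Y$ be a standard real Gaussian vector, $K$ a complex symmetric matrix with $\|K\|_2\le1/4$, and $b$ a complex vector. Direct integration gives
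$$\mathbb E\big|e^{-\frac12(Y\cdot KY-\operatorname{Tr}K)+b\cdot Y}\big|^2\le Ce^{C\|b\|^2}.\tag{12}$$

We apply this to the small blocks. In rank five, $K$ is small with zero diagonal, and $\kappa_N^{-1}$ is bounded. In rank four, $\kappa_N^{-1}$ supplies the trace subtraction up to a factor $e^{C|\Lambda|}$. There we first condition on a fixed finite number of low blocks, so that the rest of $K$ is small. By (7), the conditioned small blocks add only a bounded constant and a linear form of bounded norm.

In both ranks, the $L^2(\gamma)$ norm of the integrand over the small blocks is at most
$$C^{1+|\Lambda|}\exp\big(\operatorname{Re}\Xi''+C\|\beta\|^2+CD\big).\tag{13}$$

### 4.3 The large-field estimate

Let $\phi(s)=\min(s,s^{7/8})$. For a variable $(c,m)$ in a large block, put $t_{c,m}=|y_{c,m}|$ if $d=4$. If $d=5$, put
$$s_{c,m}=\frac{|\xi_{c,m}|}{w_m\langle m\rangle^2},\qquad t_{c,m}=\Big(\frac{w_m}{|g|}\Big)^{1/2}\langle m\rangle^2\phi(s_{c,m}).$$
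In both cases $t\ge c\,\phi(|y|)$, and $t\ge cR_m$ when $|y|\ge R_m$.

**Lemma 8.** *The exponent in (13) is at most $C|\Lambda|-c\|t\|^2$.*

*Proof for $d=4$.* On the contour, $|\arg(-\xi^2/g)|\le\theta_0/3<\pi/2$. So $\operatorname{Re}\,\xi^2/2g\le-cy^2$.

Use $|\ell(z)|\le C|z|^{7/4}$ and $\sum_{p\in\mathbb Z^3}\langle p\rangle^{-7/2}<\infty$ to get $\sum_n|\ell(z_n'')|\le C\sum t^{7/4}$. Use $|\ell'(z)|\le C|z|^{7/8}$ to get
$$|\beta_{c,l}|\le C\sum_{c',m}(\langle l\rangle+\langle m\rangle)^{-7/4}\,t_{c',m}^{7/8}.$$
This kernel is Hilbert–Schmidt, so $\|\beta\|^2\le C\sum t^{7/4}$. Finally $D\le C\sum t$. All these terms are subquadratic, and Young's inequality finishes the proof.

*Proof for $d=5$.* **One variable.** Let $f_k(\xi)=\xi^2/2\lambda+\sum_p\ell(G_k(p)\xi)$. Let $j$ be the least index in $[k,N]$ with $w_j\langle j\rangle^2\ge|\xi|$, or $j=N$ if there is none. By (2),
$$f_k(\xi)-\frac{\xi^2}{2gZ_j}=\sum_p\Big[\ell(G_k(p)\xi)-\tfrac12\xi^2G_0(p)G_j(p)\Big].$$
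This is $O(|\xi|^2/w_j^2)$, by (6) and the following bounds.

- For $|p|\le j$, estimate the two terms separately. If $j=k$, use $|\ell(z)|\le C|z|^2$. If $j>k$, use $|\ell(z)|\le C|z|$ and $|\xi|\ge cw_j\langle j\rangle^2$.
- Terms with $|p|>j$ occur only if $|\xi|\le w_j\langle j\rangle^2$. Use $|\ell_3(z)|\le C|z|^3$ and $|G_k^2-G_0G_j|\le Cw_j\langle j\rangle^2|G_0|^3$.

Thus $f_k(\xi)=\frac{\xi^2}{2gZ_j}(1+O(g))$ on the whole contour.

We check the phase. If $s\le1$, then $j=k$ and $\arg(-\xi^2)$ lies between $\arg v_k$ and $2\alpha$. If $s>1$, then (7) gives $\arg(-\xi^2)=2\alpha+O(\eta)$. In both cases
$$\big|\arg\big(-\xi^2/gZ_j\big)\big|\le|\theta|/2+0.02+O(\eta)<\pi/3.$$
Moreover $w_j/w_k\le1+\log(\langle j\rangle/\langle k\rangle)\le C\max(1,s)^{1/4}$. Hence
$$\operatorname{Re}f_k(\xi)\le-c\,\frac{|\xi|^2}{|g|w_j}\le-ct^2.\tag{14}$$

**Cross terms.** By (8),
$$|\ell(z+\tilde z)-\ell(z)-\ell(\tilde z)|\le C\min(|z\tilde z|,|z|,|\tilde z|)\le C\phi(|z|)\phi(|\tilde z|).$$
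The function $\phi$ is subadditive, and $\phi(\epsilon s)\le\epsilon^{7/8}\phi(s)$ for $\epsilon\le1$. For $n_c=m$, (D1) therefore gives
$$\phi(|z_{n,c}|)\le C|g|^{1/2}\langle m\rangle^{-1/4}\langle n\rangle^{-7/4}\,t_{c,m},\qquad|\sqrt{v_m}\,G(n)|\le C|g|^{1/2}\langle m\rangle^{-1/4}\langle n\rangle^{-7/4}.$$

Multiply two such bounds for different colours and sum over the three remaining indices. The result is at most $C|g|$ times the kernel
$$(\langle l\rangle\langle m\rangle)^{-1/4}(\langle l\rangle+\langle m\rangle)^{-1/2}.$$
This kernel is bounded on $\ell^2$, by Schur's test with weight $\langle m\rangle^{-1/2}$. Consequently
$$\Big|\Xi''-\sum f_{|m|}(\xi''_{c,m})\Big|\le C|g|\,\|t\|^2,\qquad\|\beta\|\le C|g|\,\|t\|.$$
Finally, $|\xi|/w_m=\langle m\rangle^2s\le1+|g|t^2$, so $D\le2|\Lambda|+|g|\|t\|^2$. For small $\delta_0$, (14) absorbs all these terms. ∎

### 4.4 Proof of Proposition 7

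**(a)** The bound on $F_N^\delta$ is (13) with $\Lambda=\emptyset$. The Jacobian of a large block in (10) is at most $C(1+|y|^2)$. By Lemma 8, the contribution of $\Lambda$ is at most $C\prod_{(c,k)\in\Lambda}Ce^{-cR_k^2}$. Since $R_k^2=\eta^2\langle k\rangle^{1/3}/\delta$, the sum over $\Lambda\ne\emptyset$ is at most $Ce^{-c/\delta}$.

**(b)** Fix $\Lambda$ and $y''$, and realize the small blocks for all $N$ on one probability space. By (D3) and the summable bounds above, $K$ converges in Hilbert–Schmidt norm, and $b$ and $\beta$ converge in $\ell^2$. The sum $W$ and the $O(D)$ terms converge by dominated convergence. So does $\Xi''$; in rank five, write $f_k(\xi)=\xi^2/2v_k+\sum_p\ell_3(G_k(p)\xi)$. The factor $O_N$ converges by Lemma 4. In rank five, $\kappa_N$ converges because $\operatorname{Tr}K=0$.

The integrand over the small blocks thus converges in probability. By (13), it converges in $L^1$. The bounds in (a) dominate the remaining integral over $y''$ and the sum over $\Lambda$.

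**(c)** Let $\chi_N$ be the indicator that all blocks with $k\le N$ are small. Then
$$F_N^\delta=\mathbb E_\gamma\big[\kappa_N^{-1}e^{-y\cdot Ky/2}\,\Phi_N\big],\qquad\Phi_N=\chi_Ne^{b\cdot y+W}O_N.$$

Consider a summand of $b$, $W$ or $K$ whose largest index has size $M$. By (D3), raising the cutoff changes it by at most $C\min(1,M/N)$ times its bound above. So $b$ changes by $O(N^{-1/4})$ in $\ell^2$, and $W$ by $O(N^{-1/4})$ uniformly. Lemma 4 with $L=\lfloor\sqrt N\rfloor$ gives the same rate for $O_N$. Also $\gamma(\chi_N\ne\chi_{N'})\le C/N$. Hence
$$\|\Phi_N\|_{L^4(\gamma)}\le C,\qquad\|\Phi_N-\Phi_{N'}\|_{L^2(\gamma)}\le CN^{-1/4}.\tag{15}$$

In rank four we also get $\|K_N-K_{N'}\|_2\le CN^{-1/4}$. Interpolating linearly between the two matrices, and using Hölder's inequality and (12), proves (c).

In rank five, $K_N$ converges more slowly, and we argue as follows. By (12) and (15), we may replace both $\Phi_N$ and $\Phi_{N'}$ by $\Phi_L$, at cost $O(N^{-1/8})$. For complex symmetric $\Gamma$ close to $1$, put
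$$\mathcal D_\Gamma=(\det\Gamma)^{-1/2}e^{-y\cdot(\Gamma^{-1}-1)y/2}.$$
Our weight is $\mathcal D_{\Gamma_N}$, with $\Gamma_N=(1+K_N)^{-1}$. It depends only on the Gaussian block traces.

By (12) and Cauchy's estimate, $\Gamma\mapsto\mathcal D_\Gamma$ is Lipschitz from a small Hilbert–Schmidt ball to $L^2$. Let $1_L$ project onto the blocks $k\le L$. The conditional expectation of $\mathcal D_\Gamma$ given these blocks is the density associated with the compression $1_L\Gamma1_L$. This holds for real $\Gamma$, hence for complex $\Gamma$ by analyticity. So it suffices to bound $\|1_L(\Gamma_N-\Gamma_{N'})\|_2$.

Let $\Omega=\operatorname{diag}\langle m\rangle^{1/4}$. Schur's test gives $\|\Omega^{-1}K_N\Omega\|\le C|g|$, so $\|\Omega^{-1}\Gamma_N\Omega\|\le2$. With $M=\langle m\rangle+\langle m'\rangle$,
$$\|\Omega^{-1}(K_N-K_{N'})\|_2^2\le C\sum_{m,m'}\langle m\rangle^{-1/2}M^{-2}\min(1,M/N)\le CN^{-1/2}.$$
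The resolvent identity now gives $\|1_L(\Gamma_N-\Gamma_{N'})\|_2\le CL^{1/4}N^{-1/4}\le CN^{-1/8}$.

**(d)** The bound for $\Lambda=\emptyset$ used only (D1), which holds on the disc. The integrand is holomorphic in $\sqrt g$. Changing the sign of $\sqrt g$ amounts to $y\mapsto-y$, so the integral is holomorphic in $g$. ∎

## 5. Borel summability

We use a classical approximation criterion for Gevrey expansions, and include its proof.

**Lemma 9.** *Let $f$ be bounded on a sector. Suppose that for every $\delta\le\delta_*$ there is a function $f_\delta$, holomorphic and bounded by $C$ on $|g|<\delta$, with $|f-f_\delta|\le Ce^{-c/\delta}$ on the part of the sector in that disc. Then $f$ satisfies (3), with a constant depending only on these data.*

*Proof.* Put $\delta_i=2^{-i}\delta_*$, $h_0=f_{\delta_*}$ and $h_i=f_{\delta_i}-f_{\delta_{i-1}}$. Each $h_i$ is bounded on $|g|<\delta_i$ and exponentially small on a sector of that disc. By the two-constants theorem, $|h_i|\le Ce^{-c/\delta_i}$ on $|g|\le\delta_i/2$, with a smaller $c$. Define $f_j$ as the sum over $i$ of the $j$-th Taylor coefficients of $h_i$.

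For $|g|\le\delta_*/4$, let $m$ be the last index with $|g|\le\delta_m/4$. Then $f=\sum_{i\le m}h_i+O(e^{-c/\delta_m})$. Apply Cauchy's estimates to the Taylor remainder of $h_i$ for $i\le m$, and to its Taylor polynomial for $i>m$. This gives
$$\Big|f-\sum_{j<r}f_jg^j\Big|\le C(r+1)(8|g|)^r\sum_i\delta_i^{-r}e^{-c/\delta_i}\le C^{r+1}r!\,|g|^r.$$
For larger $|g|$, use the boundedness of $f$ and $|f_j|\le C^{j+1}j!$. ∎

Let $N_\delta$ be the largest integer with $\delta\log\langle N_\delta\rangle\le c_1$. By Proposition 7(a), (c) and (d), the lemma applies to $f=F_N[P]$ with $f_\delta=F^\delta_{\min(N,N_\delta)}$, uniformly in $N$. By Proposition 7(b) and Vitali's theorem, $F_N[P]$ converges in the Borel sense on $\mathcal S$.

At fixed $N$, $F_N[1]\to1$ as $g\to0^+$. So (3) gives $|F_N[1]-1|\le C|g|$ uniformly in $N$. Estimates of the form (3) are stable under products and under composition with analytic functions. Hence $\log F_N[1]$ and $S_N[P]=F_N[P]/F_N[1]$ converge in the Borel sense on a sector of smaller radius. **This proves Theorem 1(a).**

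At fixed $N$ we have $\zeta=1+O(g)$, $\mu=1+O(g)$ and $\lambda=g+O(g^2)$. First-order perturbation theory gives $-2dg$ for the fourth cumulant of $T_0$, independently of $N$. The uniform remainder bound **proves Theorem 1(c).**

**Rank four.** We compare the two normalizations. The quantities $G^0(n)/G(n)$ and $(E_l-E_k)/(l^2-k^2)$ are quadratic polynomials in $g$, of the respective forms
$$1+g\,O(\langle n\rangle^{-1})+g^2O\big(\langle n\rangle^{-2}\log(1+\langle n\rangle)\big),\qquad1+g\,O(l^{-1})+g^2O\big(l^{-1}\log\langle l\rangle\big).$$
Subtract from their logarithms the Taylor polynomials of degree four. The remainders are $O(\langle n\rangle^{-9/2})$ and $O(l^{-9/4})$. These are summable over $n\in\mathbb Z^4$ and over $k<l$.

In (9), the exponent $\sum_m(E_m-a_m)^2/2g$ is a cubic polynomial in $g$. Also, $\log\kappa_N$ is linear in $g$ up to a convergent sum, since $G^2-(G^0)^2=O(\langle n\rangle^{-5})$.

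Thus $\log\mathcal N_N$ is a polynomial of degree at most four, plus a function $\varphi_N$ that converges uniformly on $|g|\le\delta_0$. It follows that
$$\widehat{\mathcal Z}_NS_N[P]=F_N[P]\,e^{\varphi_N-\mathcal T_N'},$$
where $\mathcal T'_N$ is the degree-four Taylor polynomial of $\varphi_N+\log F_N[1]$. Its coefficients converge. Since $\delta_0$ and $\theta_0<3\pi/2$ were arbitrary, **this proves Theorem 2(b) and the convergence in Theorem 2(a).**

## 6. Positive coupling

Now fix $g>0$, so that $\psi_m(y)=y$. In rank five, $F_N[1]\ge1/2$ for small $g$. We first obtain a lower bound in rank four for every $g$.

### 6.1 Positivity in rank four

Regard $y=(y_c)$ as block diagonal GUE matrices. The proof of Proposition 7(b) shows that $F_N[1]=\mathbb E\,\Upsilon_N(y)$, with $\Upsilon_N\to\Upsilon$ in $L^1$. The event that all blocks are small has positive probability. On it, $\Upsilon$ is the exponential of an almost surely finite quantity. So $\Upsilon$ is not the zero function.

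Let $\Theta=(\Theta_c)$ be Hermitian, block diagonal and supported on finitely many blocks. Let $\mathcal Z_N(\Theta)$ be the partition function with the extra factor $e^{-\sum_c\operatorname{Tr}\Theta_cM_c}$. For a dense set of such $\Theta$, we have $J(A+\Theta_c)J(A+2\Theta_c)\ne0$ for all $c$ and $N$.

Repeat the proof of Proposition 5 with $A+\Theta_c$ and $P=1$, keeping the blocks as matrices. This gives
$$\frac{\mathcal Z_N(\Theta)}{\mathcal N_N}=\prod_c\Big[e^{-\operatorname{Tr}\Theta_c(E-A)/g+\operatorname{Tr}\Theta_c^2/2g}\frac{J(A)}{J(A+\Theta_c)}\Big]\;\mathbb E\Big[\Upsilon_Ne^{-i\sum_c\operatorname{Tr}\Theta_cy_c/\sqrt g}\Big].$$
The ratios of the $J$'s have finite nonzero limits, because $\sum n^{-2}<\infty$.

By Cauchy–Schwarz, $\mathcal Z_N(\Theta)^2\le\mathcal Z_N(0)\mathcal Z_N(2\Theta)$. The divergent exponents linear in $\Theta$ cancel in this inequality. If $\mathbb E\Upsilon=0$, it follows that the Fourier transform of $\Upsilon$ vanishes on our dense set. By continuity it then vanishes at every finitely supported $\Theta$. This forces $\Upsilon=0$, a contradiction.

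Hence $\lim_NF_N[1]>0$. **This completes Theorem 2(a).**

### 6.2 A uniform moment bound

Return to the Hermitian intermediate fields $\sigma_c$ of variance $\lambda$, and put $H=G^{1/2}\boldsymbol\sigma G^{1/2}$. The next proof uses a stopping scale, in the spirit of Nelson's argument.

**Lemma 10.** $\mathbb E\det(1+H^2)^{-1/2}\le C\,\mathbb Ee^{-\|H\|_2^2/2}$.

*Proof.* Let $H_L$ be the compression of $H$ to $\{|n|\ge L\}$. Put
$$Q_L=\lambda^{-1}\sum_c\|\sigma_c\|_2^2+\|H_L\|_2^2,\qquad\mathcal V_L=\int e^{-Q_L/2}\,d\sigma,$$
and let $\mathbb P_L$ be the corresponding Gaussian law. For $L\ge1$ write $\sigma_{c,mm'}=((L+|m|)(L+|m'|))^{1/20}\,\tau_{c,mm'}$. We claim that
$$Q_L\ge c\sum_c\|\tau_c\|_2^2.\tag{16}$$

This is immediate in rank four. In rank five, let $j=\min(N,\max(L,|m|,|m'|))$. By (2) and (6), the coefficient of $|\sigma_{c,mm'}|^2$ in $Q_L$ is at least
$$\frac1\lambda+c\sum_{|p|>j}G_0(p)G_j(p)\ge\frac c{gw_j}.$$
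The only cross terms are $\sigma_{c,mm}\sigma_{c',m'm'}$ with $c\ne c'$. Their coefficients are at most $Cw_j^{-2}(\langle m\rangle+\langle m'\rangle)^{-1}$. By Hilbert's inequality, they are bounded by $Cg$ times the diagonal terms. Since $w_j\le C\langle j\rangle^{1/10}$, (16) follows.

By Jensen's inequality and (16),
$$\log\frac{\mathcal V_L}{\mathcal V_0}\le\tfrac12\mathbb E_L(Q_0-Q_L)\le CL^{1/5}\sum_{|n|<L}G(n)\le CL^{3.2}.\tag{17}$$

The colour-$c$ part of $H_{L/2}$ is $\bigoplus_pD_p\tau_cD_p$. Here $D_p$ is diagonal, with entries at most $C(L+|m|+|p|)^{-0.95}$. Since $\sum_p\|D_p\|^8\le CL^{-3.6}$, the seminorm $\|H_{L/2}\|_4$ is $CL^{-0.9}$-Lipschitz in $\tau$.

By (16) and convexity, its fourth moment is bounded by a constant times its value for standard GUE matrices $\tau_c$. Wick's rule then gives
$$\mathbb E_L\|H_{L/2}\|_4^4\le C\sum_p(\operatorname{Tr}D_p^2)^2\operatorname{Tr}D_p^4\le C\sum_p(L+|p|)^{-4.6}\le C.$$
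Gaussian concentration yields
$$\mathbb P_L\big(\|H_{L/2}\|_4^4>(L/2)^{3.5}\big)\le Ce^{-cL^{3.55}}.\tag{18}$$

Given $\sigma$, take the first $L\in\{1,2,4,\dots\}$ with $\|H_L\|_4^4\le L^{3.5}$. It exists because $H_L=0$ for $L>N$. Compression decreases singular values, so
$$\operatorname{Tr}\log(1+H^2)\ge\operatorname{Tr}\log(1+H_L^2)\ge\|H_L\|_2^2-\tfrac12L^{3.5}.$$
If $L>1$, the event in (18) occurs. By (17) and (18), the ratio of the two expectations in the lemma is at most $C\sum_L\exp(L^{3.5}+CL^{3.2}-cL^{3.55})<\infty$. ∎

Integrating separately over the entries inside and outside the blocks gives
$$\mathbb Ee^{-\|H\|_2^2/2}=\Big[\Big(\frac{v_0}\lambda\Big)^{1/2}\prod_{k\ge1}\Big(\frac{v_k}\lambda\Big)^2\prod_{|m|<|n|}\frac1{1+\lambda B_{mn}}\Big]^d\;\mathbb E_\gamma e^{-y\cdot Ky/2}.$$
The last factor equals $\kappa_N$ in rank five. In rank four it is at most $C\kappa_N$, since the form is nonnegative and has bounded Hilbert–Schmidt norm.

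The definition of $r$ gives the Ward identity
$$(1+\lambda B_{mn})\frac{E_n-E_m}{a_n-a_m}=1+\lambda\,\frac{r_n-r_m}{a_n-a_m}.$$
In rank five the right side is $1$. In rank four the left side is bounded below, and $\sum_{|m|<|n|}|r_n-r_m|/(n^2-m^2)\le C$. In both cases, comparison with (9) gives
$$\prod_nG(n)\;e^{d\sum_m(E_m-a_m)^2/2\lambda}\;\mathbb Ee^{-\|H\|_2^2/2}\le C\mathcal N_N.\tag{19}$$

Now complete the square, with $\tilde\rho=(E-A)/\lambda$:
$$\operatorname{Tr}AM_c+\tfrac\lambda2\operatorname{Tr}M_c^2=\operatorname{Tr}EM_c+\tfrac\lambda2\operatorname{Tr}(M_c-\tilde\rho)^2-\tfrac\lambda2\operatorname{Tr}\tilde\rho^2.$$
Introduce $\sigma_c$ for the middle term and integrate over $T$. The resulting covariance is $G^{1/2}(1+iH)^{-1}G^{1/2}$, whose $(n,n)$ entry has modulus at most $G(n)$. Also $|\det(1+iH)|=\det(1+H^2)^{1/2}$. Lemma 10, (19) and $F_N[1]\ge c$ therefore give
$$\int|T_n|^{2q}\,d\nu_N\le C\,q!\,G(n)^q,$$
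with $C$ independent of $N$, $n$ and $q$.

Since $G(n)\le C\langle n\rangle^{-2}$, the case $q=1$ gives tightness in $H^{-s}$ for $s>(d-2)/2$. Moments with unequal numbers of $T$ and $\bar T$ vanish by phase invariance. All other moments converge, and the bound above shows that their limits determine the finite-dimensional distributions. So the whole sequence $\nu_N$ converges. **This proves Theorem 1(b) and Theorem 2(c).** ∎
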